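\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheoremstyle{colon}{\medskipamount}{\medskipamount}{}{}{\bfseries}{:}{ }{}
\theoremstyle{colon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{pf}{\par\noindent{\bf Proof:}\ }{\ $\blacksquare$\par\medskip}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathbb B}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\Lev}{\mathcal L}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\begin{document}

\begin{center}
{\LARGE\bf A Schwarz lemma for hyperk\"ahler manifolds}
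\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
The Kobayashi--Eisenman pseudovolume of a complex manifold vanishes when
there are holomorphic maps from the unit ball with arbitrarily large
Jacobian at the centre. We determine how large this Jacobian can be, in
terms of the derivative, on hyperk\"ahler manifolds. If $M$ is a simple
hyperk\"ahler manifold of dimension $2n$ and $f:\B^{2n}\to M$ satisfies
$|df|\leq A$, then the Jacobian of $f$ at the origin is at most $A^n$ times
a power of $\log A$. On a torus it can be $A^{2n}$. The exponent $n$ is
attained by Lagrangian fibrations, and by the generic member of every
deformation class with $b_2\geq5$. As consequences we obtain a
transcendental form of Matsushita's bound on the dimension of fibres, and
show that the derivative of a dominating map $\C^{2n}\to M$ grows at least
linearly, up to logarithms. The upper bound needs no assumption on
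projectivity or Betti numbers.
\end{abstract}

\tableofcontents

\section{Introduction}

A complex manifold $M$ of dimension $d$ is dominable if there is a
holomorphic map $\C^d\to M$ which has rank $d$ at some point. Kobayashi's
conjectures \cite{Ko} suggest that Calabi--Yau manifolds are as far from
hyperbolic as complex tori are, and much has been proved in this direction.
Kamenova, Lu and Verbitsky \cite{KLV} showed that the Kobayashi pseudometric
vanishes on all K3 surfaces and on many hyperk\"ahler manifolds. Kamenova
and Lehn \cite{KL} extended their method. The SYZ conjecture, which both
papers assume, has since been proved \cite{O2,EM}. Buzzard and Lu \cite{BL}
showed that elliptic and Kummer K3 surfaces are dominable. After the work of
Xie and Zhao \cite{XZ}, all K3 surfaces were shown to be Oka \cite{O1}, a
property equivalent to dominability at every point \cite{ADGWX}. On the
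other hand, Wu and Zhou \cite{WZ} found blow-ups of abelian varieties on
which the pseudometric vanishes and the pseudovolume does not. Large
holomorphic balls are therefore a more delicate matter than large discs.

The large discs of \cite{KLV,KL} come from Lagrangian fibrations, either on
$M$ or on a nearby manifold. A fibration also gives balls of large volume,
which are stretched in half of the directions and not at all in the others.
By Matsushita's theorem \cite{Mat}, no other fibration does better. It is
natural to ask whether an arbitrary holomorphic map can do better. The
growth theorems of Noguchi--Winkelmann \cite{NW} and Campana--Winkelmann
\cite{CW} do not answer this. They show that a dominating map of order less
than $2$ forces a compact K\"ahler manifold to be rationally connected, and
so they do not separate a hyperk\"ahler manifold from a torus.

We prove that, up to a logarithmic factor, no holomorphic map does better
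than a Lagrangian fibration. The subsections below fix the notation.
Section \ref{s:curv} proves a rigidity property of the curvature of a
hyperk\"ahler metric, Section \ref{s:schwarz} turns it into a Schwarz lemma,
and Section \ref{s:appl} contains the applications.

Here are the main results. We write $\B$ for the unit ball of $\C^{\dim M}$,
$|\Lambda^kdf|$ for the product of the $k$ largest singular values of $df$,
and $\Jac f$ for the product of all of them. These are measured with any
fixed Hermitian metric on $M$.

\begin{theorem}\label{t:main}
Let $M$ be a compact simple hyperk\"ahler manifold of dimension $2n$. There
are constants $C,N$ such that every holomorphic map $f:\B\to M$ with
$|df|\leq A$, where $A\geq3$, satisfies
\[
\Jac f(0)\ \leq\ C(\log A)^N\sup_\B|\Lambda^ndf|\ \leq\ CA^n(\log A)^N .
\]
\end{theorem}
\begin{pf} See Theorem \ref{t:schwarz}. \end{pf}

\begin{theorem}\label{t:sharp}
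The power $A^n$ in Theorem \ref{t:main} cannot be replaced by a smaller one
if $M$ has a Lagrangian fibration. If $b_2(M)\geq5$, the same holds on a
dense $G_\delta$ subset of the deformation space of $M$.
\end{theorem}
\begin{pf} See Subsection \ref{ss:sharp}. \end{pf}

\begin{theorem}\label{t:entire}
Let $M$ be as in Theorem \ref{t:main}, and let $F:\C^{2n}\to M$ be a
holomorphic map of rank $2n$ at some point. Then there are $c>0$ and $N$
such that, for large $r$,
\[
\sup_{|z|\leq r}|dF|\ \geq\ \frac{c\,r}{(\log r)^N}.
\]
\end{theorem}
\begin{pf} See Corollary \ref{c:entire}. \end{pf}

\begin{remark}
A simpler version of the argument applies to every compact K\"ahler
$d$-fold with $c_1=0$ which is not covered by a torus, and gives the exponent
$d-1$ (Theorem \ref{t:schwarz}). Thus the trivial bound $\Jac f(0)\leq A^d$
is sharp only for torus quotients among such manifolds.
\end{remark}

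\begin{remark}
These theorems restrict the maps which can exist. They do not decide whether
every hyperk\"ahler or Calabi--Yau manifold is dominable. We also do not know
whether the logarithm is needed, whether the rate in Theorem \ref{t:entire}
is optimal, or whether $\sup|dF|$ can be replaced by the Nevanlinna
characteristic.
\end{remark}

The proof is a maximum principle argument in the tradition of Ahlfors and
Yau \cite{Yau}. The metric is Ricci-flat, so there is no negative curvature
to use. Instead, a subspace of more than half the dimension contains a
quaternionic line, and the curvature has zero trace on such a line. This
gives a Bochner inequality which is not strict. We make it strict by adding
finitely many correction terms, each of which detects one more derivative of
the curvature.

\subsection{Hyperk\"ahler metrics and quaternionic lines}

\begin{definition}
A {\bf simple hyperk\"ahler manifold} is a simply connected compact K\"ahler
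manifold $M$ such that $H^{2,0}(M)$ is spanned by a holomorphic symplectic
form $\Omega$.
\end{definition}

The theorems do not depend on the Hermitian metric, so we fix a Ricci-flat
K\"ahler metric. It is real analytic and has holonomy $Sp(n)$ \cite{Bea}.
Let $J$ be a parallel orthogonal complex structure anticommuting with the
given one, and put $E=T^{1,0}M$. The formula $je=J\bar e$ defines a parallel
antilinear isometry of $E$ with $j^2=-1$.

\begin{definition}
A {\bf quaternionic line} is a $j$-invariant complex plane $Q\subset E_x$.
It has an orthonormal basis $w_1$, $w_2=jw_1$.
\end{definition}

\begin{claim}\label{c:line}
Every complex subspace $V\subset E_x$ with $\dim V>n$ contains a
quaternionic line.
\end{claim}
\begin{pf} The subspace $V\cap jV$ is nonzero and $j$-invariant. \end{pf}

We view the curvature $R$ as a $(1,1)$-form with values in
$\operatorname{End}E$. It is skew-Hermitian on real vectors and satisfies
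$R(Jx,Jy)=R(x,y)$. Hence, for $w,l\in E_x$,
\begin{equation}\label{e:adj}
R(\bar w,l)^*=-R(w,\bar l)=-R(\overline{jw},jl).
\end{equation}
For an orthonormal basis $w_i$ of a quaternionic line we obtain
\begin{equation}\label{e:trace}
\sum_iR(\bar w_i,w_i)=0,\qquad \sum_i(\nabla_{w_i}R)(\bar w_i,l)=0 .
\end{equation}
The first identity is the second equality of \eqref{e:adj} with $l=w=w_1$.
It holds equally for $\nabla_lR$, and the Bianchi identity
$(\nabla_wR)(\bar w,l)=(\nabla_lR)(\bar w,w)$ then gives the second. On any
Ricci-flat K\"ahler manifold, \eqref{e:trace} holds for an orthonormal basis
of $Q=E_x$. In both situations we put
\[
\Delta_Q=\tfrac12\sum_i\left(\nabla^2_{w_i,\bar w_i}
+\nabla^2_{\bar w_i,w_i}\right).
\]
The Levi form of a function $\varphi$ is denoted by
$\Lev\varphi(w)=\partial\bar\partial\varphi(w,\bar w)$. Thus
$\Delta_Q\varphi=\sum_i\Lev\varphi(w_i)$.

\subsection{Framed leaves}

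Let $M$ be a compact Ricci-flat K\"ahler manifold of dimension $d$.

\begin{definition}
A {\bf framed leaf} of dimension $p$ is an immersed complex submanifold
$Y\to M$, not necessarily closed, together with a holomorphic frame
$v_1,\dots,v_d$ of $E|_Y$ such that $v_1,\dots,v_p$ span $T^{1,0}Y$. Its
{\bf potentials} are
\[
u_k=\log|v_1\wedge\dots\wedge v_k|^2\quad(1\leq k\leq d),\qquad u_0=0 .
\]
\end{definition}

We give $Y$ the induced metric and write $D$ for its Levi-Civita connection.
The Gram--Schmidt process turns $(v_k)$ into a unitary frame $(e_k)$, in
which we write endomorphisms of $E|_Y$ as matrices. Let $\theta$ be the
connection matrix of this frame and let $\alpha=\theta^{1,0}$, so that
$\theta=\alpha-\alpha^*$. The connection $D$ acts on the entries of $\alpha$,
which are $1$-forms on $Y$, and $|\alpha|$ is the Hilbert--Schmidt norm. The
second fundamental form of $Y$ is a block of $\alpha$. The following are the
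usual Pl\"ucker formulas.

\begin{lemma}\label{l:frame}
The matrix $\alpha$ is lower triangular, with
$\alpha_{kk}=\frac12\partial(u_k-u_{k-1})$. Let $\tau$ be the operation
which keeps the entries of a matrix below the diagonal, halves those on it,
and deletes the rest. For $w,l\in T^{1,0}Y$,
\begin{align}
(D_{\bar w}\alpha)(l)&=\tau\big(R(\bar w,l)+[\alpha(w)^*,\alpha(l)]\big),
\label{e:dbar}\\
\Lev u_k(w)&=\sum_{m\leq k<i}|\alpha_{im}(w)|^2+\sum_{m\leq k}R(\bar w,w)_{mm}.
\label{e:levi}
\end{align}
In particular $u_d$ is pluriharmonic.
\end{lemma}
\begin{pf}
We have $v=eb$, where $b$ is upper triangular and
$b_{kk}=e^{(u_k-u_{k-1})/2}$. Since $v$ is holomorphic,
$-\alpha^*=\theta^{0,1}=-(\bar\partial b)b^{-1}$. This is the first
statement. The $(1,1)$-part of $d\theta+\theta\wedge\theta=R$ reads
\[
\bar\partial\alpha-\partial\alpha^*
=R+\alpha\wedge\alpha^*+\alpha^*\wedge\alpha .
\]
Below the diagonal the left side is $\bar\partial\alpha$, and on the
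diagonal it is $2\bar\partial\alpha$. This gives \eqref{e:dbar}. Adding the
first $k$ diagonal entries of \eqref{e:dbar}, with $l=w$, gives
\eqref{e:levi}.
\end{pf}

\section{Curvature along quaternionic lines}\label{s:curv}

In this section $M$ is a simple hyperk\"ahler manifold.

\subsection{Derivatives of the curvature}

We use the standard description $TM\otimes\C=E\otimes H$, where $H=\C^2$ is
a trivial bundle \cite{Sal}. Explicitly, $e\otimes h_1=e$ and
$e\otimes h_2=Je$. For a quaternionic line $Q$ we have
$Q\otimes H=Q\oplus\bar Q$. Let $\epsilon$ be the skew form on $H$ with
$\epsilon(h_1,h_2)=1$. The curvature acts only on the factor $E$, and
\begin{equation}\label{e:spinor}
\Omega\big(R(a\otimes h,b\otimes h')c,c'\big)=\epsilon(h,h')\,\Psi(a,b,c,c')
\end{equation}
for a symmetric $4$-tensor $\Psi$ on $E$. The Bianchi identity says that
$(\nabla_{a\otimes h}\Psi)(b,\dots)$ is symmetric in $a$ and $b$. For
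$\zeta\in H$ and $k\geq0$, put
\[
\Psi_k^\zeta(a_1,\dots,a_k,b_1,\dots,b_4)=
(\nabla^k_{a_1\otimes\zeta,\dots,a_k\otimes\zeta}\Psi)(b_1,\dots,b_4).
\]
These are Kapranov's tensors \cite{Kap} for the complex structures of the
twistor family. They are homogeneous polynomials in $\zeta$, and
$\partial_h$ denotes the derivative in $\zeta$ in the direction $h$.

\begin{definition}
A {\bf quadratic expression of weight $k$} is a linear combination, with
constant coefficients, of tensors of the following kind. Take
$\Psi_i^\zeta\otimes\Psi_{k-i}^\zeta$, contract one slot of the first factor
with one slot of the second by $\Omega^{-1}$, and permute the remaining
slots. We write $q_k^\zeta$ for any such expression, and put $q_{-1}^\zeta=0$.
\end{definition}

Part (c) of the next lemma is a form of Pleba\'nski's second heavenly
equation \cite{Pl}.

\begin{lemma}\label{l:struct}
The tensors $\Psi_k^\zeta$ are symmetric, and

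(a) $\nabla_{a\otimes\zeta}\Psi_k^\zeta=\Psi_{k+1}^\zeta(a,\dots)$;

(b) $\nabla_{a\otimes h}\Psi_k^\zeta=
\frac1{k+1}\,\partial_h\Psi_{k+1}^\zeta(a,\dots)
+\epsilon(h,\zeta)\,q_{k-1}^\zeta(a,\dots)$;

(c) $\Delta_Q\Psi_k^\zeta=q_k^\zeta(w_1,w_2,\dots)$ for a quaternionic line
$Q$ with orthonormal basis $w_1$, $w_2=jw_1$.
\end{lemma}
\begin{pf}
In an iterated covariant derivative of $\Psi$, interchange two adjacent
directions $a\otimes h$ and $a'\otimes h'$. By the Ricci identity, the
Leibniz rule and \eqref{e:spinor}, the result changes by $\epsilon(h,h')$
times a sum of products of two derivatives of $\Psi$, contracted once by
$\Omega^{-1}$. In these products the other directions keep their
$H$-components.

If all the $H$-components equal $\zeta$, the change is zero. With the
Bianchi identity, this proves the symmetry. Part (a) is the definition.

Next consider a derivative of order $k+1$ in which one $H$-component is $h$
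and the others are $\zeta$. An interchange now changes it by a term
$\epsilon(h,\zeta)q_{k-1}^\zeta$. Modulo such terms we can move any
direction to the innermost place, where the Bianchi identity exchanges its
$E$-component with an argument of $\Psi$. So modulo such terms the
derivative is symmetric in all its $E$-arguments, and does not depend on the
position of $h$. The tensor $\partial_h\Psi_{k+1}^\zeta$ is the sum over the
$k+1$ positions, which gives (b).

For (c), we may assume $\zeta\neq0$ and choose $h$ with
$\epsilon(h,\zeta)=1$. The operator $\Delta_Q$ is a constant multiple of
\[
\nabla^2_{w_1\otimes h,\,w_2\otimes\zeta}
-\nabla^2_{w_2\otimes h,\,w_1\otimes\zeta}.
\]
The order of differentiation does not matter here, because the two curvature
terms cancel by \eqref{e:spinor}. Apply (a) and then (b). The terms with
$\Psi^\zeta_{k+2}$ cancel by symmetry.
\end{pf}

We shall use repeatedly that, of any three arguments of a term in a
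quadratic expression, two belong to the same factor.

\subsection{A rigidity theorem}

\begin{theorem}\label{t:rigid}
There is no quaternionic line $Q$ such that $\Psi_k^\zeta(e,e',\dots)=0$ for
all $e,e'\in Q$, all $k\geq0$ and all $\zeta\in H$.
\end{theorem}

The proof uses the following theorem of Nomizu \cite{No}. Let $x$ be a point
of a simply connected real analytic Riemannian manifold, and let $\xi$ be a
tangent vector at $x$ with $\nabla_\xi\nabla^kR=0$ for all $k\geq0$. Then
there is a global Killing field with value $\xi$ at $x$.

\medskip
\begin{pf}
Let $\mathcal F\to M$ be the compact bundle of $Sp(n)$-frames. Components of
tensors are real analytic functions on $\mathcal F$. Covariant
differentiation is given by the standard horizontal vector fields $X_\xi$,
where $\xi$ lies in the model tangent space. Fix a quaternionic line $Q_0$
in the model space, and let $\R^4$ be the real part of $Q_0\otimes H$. Let
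$\mathcal I$ be the ideal of analytic functions generated by the components
of all $\Psi_k^\zeta(e,e',\dots)$ with $e,e'\in Q_0$. Suppose that its zero
set $Z$ is not empty.

We claim that $X_\xi\mathcal I\subset\mathcal I$ for $\xi\in\R^4$. Apply
Lemma \ref{l:struct}(b), with $a\in Q_0$, to a generator. The first term is
a linear combination of generators, since $\Psi^\zeta_{k+1}$ is polynomial
in $\zeta$. The quadratic term has three arguments in $Q_0$, so each of its
summands has a factor in $\mathcal I$. This proves the claim.

Along an integral curve of $X_\xi$ starting in $Z$, every generator therefore
vanishes to infinite order, and hence identically. So the flows of the
$X_\xi$ preserve $Z$. An orbit of these flows in $Z$ is an immersed
submanifold \cite{Na}. The bracket $[X_\xi,X_{\xi'}]$ is the vertical field
given by $-R(\xi,\xi')$, and it vanishes on $Z$ by \eqref{e:spinor}. Thus
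the flows commute on the orbit, and we obtain a map $\R^4\to Z$. We pull
back all functions to $\R^4$. They are bounded, and $\Delta_{Q_0}$ becomes a
multiple of the Euclidean Laplacian.

Let $e\in Q_0$. By Lemma \ref{l:struct}(c), the Laplacian of
$\Psi_k^\zeta(e,\dots)$ is a quadratic expression with three arguments in
$Q_0$, so it is zero. By Liouville's theorem, all components of
$\Psi_k^\zeta(e,\dots)$ are constant on $\R^4$.

Now apply Lemma \ref{l:struct}(c) to an arbitrary component of
$\Psi_k^\zeta$. A summand with $w_1$ and $w_2$ in the same factor is zero.
A summand with them in different factors is constant, by the previous
paragraph. A bounded function on $\R^4$ with constant Laplacian is constant.
So all components of all $\Psi_k^\zeta$ are constant on $\R^4$.

By Lemma \ref{l:struct}(b), the algebra generated by these components is
closed under all standard horizontal fields. It therefore contains the
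components of every $\nabla^kR$. Hence $\nabla_\xi\nabla^kR=0$ at a point of
$M$, for all $k$ and some $\xi\neq0$. Nomizu's theorem gives a nonzero
Killing field on $M$. On a compact Ricci-flat manifold such a field is
parallel, which is impossible when the holonomy is $Sp(n)$.
\end{pf}

The space of all quaternionic lines of $M$ is compact, so we obtain the
following.

\begin{corollary}\label{c:finite}
There are an integer $k_0$, a finite set $\Sigma$ of unit vectors in $H$, and
$c>0$ with this property. For every quaternionic line $Q$ there are
$k\leq k_0$, $\zeta\in\Sigma$ and unit vectors $e,e'\in Q$ such that
$|\Psi_k^\zeta(e,e',\dots)|\geq c$. $\blacksquare$
\end{corollary}

\section{The Schwarz lemma}\label{s:schwarz}

We treat two cases together.
\begin{itemize}
\item[(HK)] $M$ is simple hyperk\"ahler, $d=2n$ and $p=n+1$.
\item[(CY)] $M$ is a compact Ricci-flat K\"ahler $d$-fold which is not flat,
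and $p=d$.
\end{itemize}
By the theorems of Yau and Bieberbach, (CY) covers the compact K\"ahler
manifolds with $c_1=0$ which have no finite unramified cover by a torus.

Let $Y$ be a framed leaf of dimension $p$. At a point of $Y$, the letter $Q$
denotes a quaternionic line in $T^{1,0}Y$ in case (HK), which exists by Claim
\ref{c:line}, and the whole of $T^{1,0}Y$ in case (CY). In both cases
\eqref{e:trace} holds. The second fundamental form of $Y$ vanishes on
$(w,\bar w)$, so $\Delta_Q$ of a tensor on $M$ may be computed on $M$ or
on $Y$.

In this section $c,C>0$, and the constants in $O(\cdot)$, depend only on $M$
and its metric. The parameter $K\geq1$ will be large.

\begin{definition}
A point of a framed leaf is {\bf $K$-bounded} if at this point
$|\alpha|\leq e^K$ and $|u_k|\leq K$ for all $k$.
\end{definition}

\subsection{Bochner inequalities}

On $Y$ put
\[
U=\sum_{k=1}^d\Big(u_k+\frac{u_k^2}{4K}\Big),\qquad
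P=K^4+|\alpha|^2,\qquad G_0=P^{1/K}.
\]
At a $K$-bounded point, $|U|\leq CK$ and $1\leq G_0\leq C$. For an
orthonormal basis $w_i$ of $Q$, define $a,X\geq0$ by
\[
a^2=\sum_i|\alpha(w_i)|^2,\qquad
X^2=\sum_i\big(|D_{w_i}\alpha|^2+|D_{\bar w_i}\alpha|^2\big).
\]

\begin{lemma}\label{l:bochner}
At a $K$-bounded point the following hold.

(a) For every unit vector $w\in T^{1,0}Y$,
\[
\Lev u_p(w)\geq-C,\qquad \Lev U(w)\geq \frac cK|\alpha(w)|^2-C,\qquad
\Lev G_0(w)\geq-CP .
\]

(b) If $|\alpha|\leq K^2/2$, then
\[
\Delta_Qu_p\geq0,\qquad \Delta_QU\geq \frac cKa^2,\qquad
\Delta_QG_0\geq cK^{-5}X^2-CKa .
\]
\end{lemma}
\begin{pf}
We have
\[
\Lev U(w)=\sum_k\Big(1+\frac{u_k}{2K}\Big)\Lev u_k(w)
+\frac1{2K}\sum_k|\partial u_k(w)|^2,
\]
and the coefficients $1+u_k/2K$ lie in $[\frac12,\frac32]$. By Lemma
\ref{l:frame}, the first sum controls the entries of $\alpha(w)$ below the
diagonal, up to curvature terms, and the second controls the diagonal. The
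curvature terms are bounded, and by \eqref{e:trace} their sum over the $w_i$
is zero. This proves the statements about $u_p$ and $U$.

For a unit vector $w$ put $x=|D_w\alpha|$ and $y=|D_{\bar w}\alpha|$. By
\eqref{e:dbar} and \eqref{e:trace},
\begin{equation}\label{e:div}
y\leq C(1+|\alpha|^2),\qquad \sum_i(D_{\bar w_i}\alpha)(w_i)=O(a^2).
\end{equation}
Differentiate \eqref{e:dbar} in the direction $w$. For a unit vector $l$,
\begin{multline}\label{e:second}
(D^2_{w,\bar w}\alpha)(l)=\tau\Big((\nabla_wR)(\bar w,l)
+\big[((D_{\bar w}\alpha)(w))^*,\alpha(l)\big]\\
+\big[\alpha(w)^*,(D_w\alpha)(l)\big]\Big)+O(|\alpha(w)|).
\end{multline}
The last term comes from the derivative of the frame and from the second
fundamental form. Furthermore,
\begin{equation}\label{e:LP}
\Lev P(w)=x^2+y^2+\langle D^2_{w,\bar w}\alpha,\alpha\rangle
+\langle\alpha,D^2_{\bar w,w}\alpha\rangle,\qquad
|\partial P(w)|\leq|\alpha|(x+y).
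\end{equation}
The two second derivatives differ by the curvature of $Y$ on $(w,\bar w)$.
By the Gauss equation, this is a block of $R(w,\bar w)$ plus
$O(|\alpha(w)|^2)$. Finally, with $s=1/K$,
\begin{equation}\label{e:power}
\Lev G_0(w)=sP^{s-1}\Big(\Lev P(w)-(1-s)\frac{|\partial P(w)|^2}{P}\Big).
\end{equation}

For (a), note that $y\leq CP$. Then \eqref{e:second} and \eqref{e:LP} give
\[
\Lev P(w)\geq x^2-CPx-CP^2,\qquad |\partial P(w)|^2/P\leq x^2+CPx+CP^2 .
\]
The bracket in \eqref{e:power} is thus at least
$sx^2-CPx-CP^2\geq-CP^2/s$. Since $P^s\leq C$, we get $\Lev G_0(w)\geq-CP$.

For (b), sum over $w=w_i$. By \eqref{e:trace} and \eqref{e:div}, the sum of
the expressions \eqref{e:second} is $O(a+a^2|\alpha|+aX)$, and the sum of the
curvature terms of $Y$ is $O(a^2)$. Since $a\leq|\alpha|\leq K^2$,
\[
\Delta_QP\geq X^2-C(K^2a+K^4a^2+K^2aX)\geq\tfrac9{10}X^2-CK^6a .
\]
Also $|\alpha|^2\leq P/5$, so $\sum_i|\partial P(w_i)|^2/P\leq\frac25X^2$.
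It remains to use \eqref{e:power} and
$cK^{-5}\leq sP^{s-1}\leq CK^{-5}$.
\end{pf}

\subsection{Correction terms from the curvature}

In this subsection we are in case (HK). The dimension of
$T^{1,0}Y\cap jT^{1,0}Y$ may jump, so we replace the projection onto this
space by a smooth operator. Let $\Pi$ and $\Pi'$ be the orthogonal
projections of $E|_Y$ onto $T^{1,0}Y$ and $jT^{1,0}Y$. For $0<\eta\leq1$ put
\[
S=(1-\Pi)+(1-\Pi'),\qquad \Gamma=(1+\eta^{-2}S)^{-1}.
\]
Then $0\leq\Gamma\leq1$, and $\Gamma$ is the identity on $Q$. For a unit
vector $e'\in E$ we have $\langle S\Gamma e',\Gamma e'\rangle\leq\eta^2$.
Therefore
\begin{equation}\label{e:near}
\text{both $\Gamma e'$ and $j\Gamma e'$ lie within $\eta$ of $T^{1,0}Y$.}
\end{equation}
With $k_0$ and $\Sigma$ as in Corollary \ref{c:finite}, define bounded smooth
functions on $Y$ by
\[
G_k=\sum_{\zeta\in\Sigma}\big|\Psi_{k-1}^\zeta(\Gamma\,\cdot\,,\dots)\big|^2
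\qquad(1\leq k\leq k_0),
\]
where $\Gamma$ is inserted in the first slot only. For $0\leq k\leq k_0$ let
\[
b_k=\max\big\{|\Psi_k^\zeta(e,\Gamma e',\dots)|\ :\ \zeta\in\Sigma,\
e\in Q,\ e'\in E,\ |e|=|e'|=1\big\}.
\]
Corollary \ref{c:finite} gives
\begin{equation}\label{e:sumb}
b_0^2+\dots+b_{k_0}^2\geq c .
\end{equation}

\begin{lemma}\label{l:corr}
At a $K$-bounded point the following hold for $0\leq k\leq k_0$.

(a) $\Lev G_k(w)\geq-C\eta^{-4}P$ for every unit vector $w\in T^{1,0}Y$.

(b) If $|\alpha|\leq K^2/2$, then
\[
\Delta_QG_k\geq cK^{-5}b_k^2-C\Big(\eta+K^2\eta^{-4}a+\sum_{i<k}b_i\Big).
\]
\end{lemma}
\begin{pf}
Let $k=0$. Part (a) is contained in Lemma \ref{l:bochner}. For (b), take unit
vectors $w\in Q$ and $e'\in E$, and put $l=\Gamma e'$. By \eqref{e:dbar} and
\eqref{e:near}, the entries of $R(\bar w,l)$ on and below the diagonal are
$O(X+K^2a+\eta)$. The same holds for $R(\overline{jw},jl)$. By \eqref{e:adj}
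this matrix is $-R(\bar w,l)^*$, so the bound holds for all entries of
$R(\bar w,l)$. In view of \eqref{e:spinor},
\[
b_0\leq C(X+K^2a+\eta).
\]
Now (b) follows from Lemma \ref{l:bochner}(b) and $a^2\leq K^2a$.

Let $k\geq1$. We first differentiate $\Gamma$. In the unitary frame $\Pi$ is
a constant matrix, so
\[
\nabla_v\Pi=[\theta(v),\Pi],\qquad
\nabla^2_{v,v'}\Pi=[(D_v\theta)(v'),\Pi]+[\theta(v),[\theta(v'),\Pi]].
\]
Here $(D_{\bar w}\theta)(w)=(D_{\bar w}\alpha)(w)$, and $(D_w\theta)(\bar w)$
is minus its adjoint. Since $j$ is parallel, the derivatives of $\Pi'$ obey
the same bounds as those of $\Pi$. Moreover
$\nabla\Gamma=-\eta^{-2}\Gamma(\nabla S)\Gamma$. By \eqref{e:div}, the first
derivatives of $\Gamma$, and the derivatives $\nabla^2_{w,\bar w}\Gamma$ and
$\nabla^2_{\bar w,w}\Gamma$, are $O(\eta^{-4}P)$. This gives (a). By the
second formula in \eqref{e:div},
\[
|\nabla_{w_i}\Gamma|+|\nabla_{\bar w_i}\Gamma|\leq C\eta^{-2}a,\qquad
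|\Delta_Q\Gamma|\leq C\eta^{-4}a^2 .
\]
For $T=\Psi_{k-1}^\zeta(\Gamma\,\cdot\,,\dots)$ we have
\[
\Delta_Q|T|^2=\sum_i\big(|\nabla_{w_i}T|^2+|\nabla_{\bar w_i}T|^2\big)
+2\operatorname{Re}\langle\Delta_QT,T\rangle .
\]
If $e\in Q$, then $e\otimes\zeta$ lies in the span of the $w_i$ and
$\bar w_i$. By Lemma \ref{l:struct}(a), the gradient terms, summed over
$\zeta\in\Sigma$, are therefore at least $cb_k^2-C\eta^{-4}a^2$. By Lemma
\ref{l:struct}(c),
\[
\Delta_QT=q_{k-1}^\zeta(w_1,w_2,\Gamma\,\cdot\,,\dots)
+O(\eta^{-2}a+\eta^{-4}a^2).
\]
In each summand of the quadratic expression, two of the three displayed
arguments lie in the same factor $\Psi_i^\zeta$, with $i<k$. Since
$w_2=\Gamma w_2$, that summand is $O(b_i)$. Using $a^2\leq K^2a$ once more,
we obtain (b).
\end{pf}

\subsection{A strict inequality}

We now add up the correction terms. The pattern of coefficients below is
borrowed from the theory of hypocoercivity \cite{Vi}.

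\begin{proposition}\label{p:weight}
In cases (HK) and (CY) there is a constant $N_0$ with the following property.
For $K\geq N_0$, every framed leaf of dimension $p$ carries a smooth function
$W$ such that, at each $K$-bounded point,
\[
|W|\leq1,\qquad \max_{|w|=1}\Lev(u_p+W)(w)\geq K^{-N_0}.
\]
The value of $W$ at a point is a continuous function of the frame $(v_k)$ and
of $|\alpha|$ at that point.
\end{proposition}
\begin{pf}
Consider case (HK). Put
\[
\rho=K^{-11\cdot3^{k_0+3}},\qquad \eta=\rho^{1/10},\qquad
\delta_k=\rho^{\,1-3^{-k-3}}\quad(0\leq k\leq k_0).
\]
The $\delta_k$ decrease, $\delta_0\leq\rho^{0.95}$ and
$\delta_{k_0}=K^{11}\rho$. Comparing exponents, we find
\begin{equation}\label{e:exps}
\delta_k\eta\leq\rho,\qquad \delta_k^2\eta^{-8}\leq\rho,\qquad
\delta_k^2/\delta_i\leq\rho\quad(i<k).
\end{equation}
Define
\[
W=K^{-2}\Big(U+\sum_{k=0}^{k_0}\delta_kG_k\Big).
\]
At a $K$-bounded point $|W|\leq C/K$. We distinguish two possibilities at
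such a point.

Suppose that $|\alpha|\geq K^2/2$, so that $P\leq5|\alpha|^2$. Choose a unit
vector $w$ with $|\alpha(w)|^2\geq|\alpha|^2/p$. By parts (a) of Lemmas
\ref{l:bochner} and \ref{l:corr},
\[
\Lev(u_p+W)(w)\geq-C+K^{-2}\Big(\frac cK-C\rho^{1/2}\Big)|\alpha|^2 .
\]
For large $K$ this is at least $cK-C\geq1$.

Suppose that $|\alpha|\leq K^2/2$. By parts (b) of the same lemmas,
\[
K^2\Delta_QW\geq\frac cKa^2+\sum_k\delta_k\Big(cK^{-5}b_k^2
-C\Big(\eta+K^2\eta^{-4}a+\sum_{i<k}b_i\Big)\Big).
\]
Use the inequality between the arithmetic and geometric means. The terms
$C\delta_kK^2\eta^{-4}a$ are absorbed by $ca^2/K$, each at the cost of
$CK^5\delta_k^2\eta^{-8}$. The terms $C\delta_kb_i$ are absorbed by half of
$cK^{-5}\delta_ib_i^2$, each at the cost of $CK^5\delta_k^2/\delta_i$. By
\eqref{e:exps} and \eqref{e:sumb},
\[
K^2\Delta_QW\geq cK^{-5}\delta_{k_0}\sum_kb_k^2-CK^5\rho
\geq(cK^6-CK^5)\rho .
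\]
Since $\Delta_Qu_p\geq0$, for large $K$ we have $\Lev(u_p+W)(w_i)\geq\rho$ for
$i=1$ or $i=2$. This settles case (HK).

In case (CY), suppose first that $|\alpha|\leq K^2/2$. Formula \eqref{e:dbar}
and the first equality in \eqref{e:adj} give $|R|\leq C(X+K^2a)$. Hence
$\Delta_QG_0\geq c_1K^{-5}|R|^2-CKa$ for some constant $c_1>0$. Here
$\Delta_Q$ is a multiple of the Laplacian of $M$. Let $m>0$ be the mean of
$|R|^2$, solve $\Delta_Q\psi=m-|R|^2$ on $M$, and put
\[
W=K^{-2}\big(U+K^{-9}G_0+c_1K^{-14}\psi\big).
\]
Then
\[
K^2\Delta_QW\geq \frac cKa^2-CK^{-8}a+c_1mK^{-14}\geq c_1mK^{-14}-CK^{-15},
\]
which suffices. If $|\alpha|\geq K^2/2$, we argue as in case (HK).
\end{pf}

\subsection{The maximum principle}

\begin{theorem}\label{t:schwarz}
In cases (HK) and (CY) there are constants $C,N$ such that every holomorphic
map $f:\B\to M$ with $|df|\leq A$, where $A\geq3$, satisfies
\[
\Jac f(0)\leq C(\log A)^N\sup_\B|\Lambda^{p-1}df| .
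\]
\end{theorem}
\begin{pf}
Let $s_1\geq\dots\geq s_d$ be the singular values of $df$. If
$\Jac f(0)\leq1$, then
$\Jac f(0)\leq\Jac f(0)^{(p-1)/d}\leq|\Lambda^{p-1}df(0)|$. So assume
$\Jac f(0)\geq1$. Put
\[
\ell=\log A,\qquad \chi=1-4|z|^2,\qquad
\varphi=\log\big(\chi^{\,d-p+1}\Jac f\big),
\]
and consider the compact set
$\mathcal S=\{z:\ |z|<\frac12,\ \varphi(z)\geq-p-2\}$.

Let $\xi=(\xi_1,\dots,\xi_d)$ be a unitary basis of $\C^d$ and let
$z\in\mathcal S$. Near $z$, the restriction of $f$ to the affine plane
$z+\langle\xi_1,\dots,\xi_p\rangle$ is a framed leaf, with $v_k=df(\xi_k)$.

We check that $z$ is a $K$-bounded point of this leaf, for $K=C_1\ell$ and a
large constant $C_1\geq N_0$. On $\mathcal S$ we have $\Jac f\geq e^{-p-2}$,
so all singular values lie between $A^{-C}$ and $A$. This gives
$|u_k|\leq C\ell$. The ball of radius $c/A$ about $z$ is mapped into one chart
of a fixed finite atlas. By the Cauchy estimates, the covariant derivatives of
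the $v_k$ along Euclidean unit vectors are $O(A^2)$. The Gram--Schmidt process
and the passage to the induced metric cost a fixed power of $A$. Hence
$|\alpha|\leq A^C$, as required.

Proposition \ref{p:weight} now provides a continuous function $W(z,\xi)$ with
$|W|\leq1$ on $\mathcal S\times U(d)$. Let $(z,\xi)$ be a point of this set
at which
\[
\Phi=u_p+W+2\ell\varphi
\]
is maximal. Everywhere $u_p\leq2p\ell$. At the origin $u_p\geq0$ for a
suitable basis, because $\Jac f(0)\geq1$. Comparing the two values of $\Phi$,
we get
\begin{equation}\label{e:compare}
\varphi(z)\geq\log\Jac f(0)-p-1 .
\end{equation}
In particular $z$ is an interior point of $\mathcal S$.

The function $\varphi$ does not depend on the basis. So the maximality in
$\xi$ gives $|v_1\wedge\dots\wedge v_p|\geq e^{-1}s_1\cdots s_p$ at $z$. On
the plane $\langle\xi_1,\dots,\xi_p\rangle$, the product of the $p-1$ largest
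singular values of $df$ is at most $s_1\cdots s_{p-1}$. The smallest one is
therefore at least $s_p/e$. Thus a unit tangent vector $w$ of the leaf at $z$
has Euclidean length at most $e/s_p$, and
\[
-\Lev(\log\chi)(w)\leq\frac{4e^2}{\chi^2s_p^2}.
\]

Keep $\xi$ fixed and restrict $\Phi$ to the leaf through $z$. Its Levi form
at $z$ is nonpositive, and $2\log\Jac f=u_d$ is pluriharmonic. For the vector
$w$ of Proposition \ref{p:weight} we obtain
\[
K^{-N_0}\leq\Lev(u_p+W)(w)\leq\frac{C\ell}{\chi^2s_p^2}.
\]
So $\chi s_p\leq C\ell^{(N_0+1)/2}$ at $z$. Finally, by \eqref{e:compare},
\[
e^{-p-1}\Jac f(0)\leq\chi^{\,d-p+1}\Jac f(z)
\leq s_1\cdots s_{p-1}\,(\chi s_p)^{d-p+1}
\leq C\ell^N|\Lambda^{p-1}df(z)| ,
\]
where $N=(d-p+1)(N_0+1)/2$.
\end{pf}

\section{Entire maps and Lagrangian fibrations}\label{s:appl}

\subsection{Entire maps}

\begin{corollary}\label{c:entire}
Let $F:\C^d\to M$ be holomorphic and of rank $d$ at some point. Put
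$\gamma=1$ in case (HK) and $\gamma=1/(d-1)$ in case (CY). Then there are
$c>0$ and $N$ such that, for large $r$,
\[
A_r:=\sup_{|z|\leq r}|dF|\geq c\,r^\gamma(\log r)^{-N}.
\]
\end{corollary}
\begin{pf}
After a translation, $\Jac F(0)\neq0$. We may assume that $A_r\leq r$. Theorem
\ref{t:schwarz}, applied to $f(z)=F(rz)$ with $A=r^2$, gives
\[
r^d\Jac F(0)\leq C(\log r)^N(rA_r)^{p-1}.
\]
It remains to note that $(d-p+1)/(p-1)=\gamma$.
\end{pf}

The next statement is a form of Matsushita's bound in which the fibres need
not be compact, closed or disjoint.

\begin{corollary}\label{c:tube}
Let $M$ be a simple hyperk\"ahler manifold of dimension $2n$, and let
$V\subset\C^{2n-k}$ be open. Suppose that a holomorphic map
$F:\C^k\times V\to M$ has rank $2n$ at some point and satisfies
\begin{equation}\label{e:tube}
|d_zF(z,t)|\leq C,\qquad |d_tF(z,t)|\leq C(1+|z|)
\end{equation}
for some constant $C$. Then $k\leq n$.
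\end{corollary}
\begin{pf}
After an affine change of the variables $z$ and $t$, the set $V$ contains the
unit ball and $\Jac F(0,0)\neq0$. The maps $f_r(z,t)=F(rz,t)$ satisfy
\begin{equation}\label{e:fr}
\Jac f_r(0)=r^k\Jac F(0,0),\qquad \sup_\B|df_r|=O(r).
\end{equation}
Apply Theorem \ref{t:main} and let $r\to\infty$.
\end{pf}

\subsection{Sharpness}\label{ss:sharp}

We prove Theorem \ref{t:sharp}. Suppose first that $M$ has a Lagrangian
fibration. Over a small ball $V$ of regular values, choose a section and a
basis of the vertical translation fields. Their flows define a local
biholomorphism $F:\C^n\times V\to M$, with $F(z+\lambda(t),t)=F(z,t)$ for
every section $\lambda$ of the period lattice. Shrink $V$. Given $(z,t)$,
there is a section $\lambda$ with $|z-\lambda(t)|\leq C$, and its derivative
is $O(1+|z|)$. Differentiating the periodicity relation gives \eqref{e:tube}.
So \eqref{e:fr} holds with $k=n$, and the exponent $n$ cannot be lowered.

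Now let $b_2(M)\geq5$, and let $\{M_t\}$ be the Kuranishi family of $M$, with
a smooth family of Hermitian metrics. For $m\geq3$ let $O_m$ be the set of
$t$ for which there are $A>m$ and a holomorphic map $f:\B\to M_t$ with
\[
\sup_\B|df|<A,\qquad \Jac f(0)>A^{n-1/m}.
\]
This set is open, by the argument used for semicontinuity in \cite{KLV}.
Indeed, after a slight dilation $f$ is defined near $\bar\B$. Its graph has a
Stein neighbourhood in the product of $\C^{2n}$ with the total space
\cite{Siu}. There the coordinate vector fields of the base lift to
holomorphic fields with zero $\C^{2n}$-component, and their flows move $f$ to
the nearby fibres.

By the first paragraph, $O_m$ contains every $t$ such that $M_t$ has a
Lagrangian fibration. These parameters are dense, by the following standard
argument. By Meyer's theorem the Beauville--Bogomolov--Fujiki form has a
rational isotropic vector, so rational isotropic lines are dense among the
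real ones. Every period is orthogonal to a real isotropic line. It can
therefore be approximated by periods for which the N\'eron--Severi group is
$\Z v$, with $v$ isotropic. For such a period the K\"ahler cone is the
positive cone \cite{Bou}, so $v$ or $-v$ is nef. A nonzero nef isotropic
integral class defines a Lagrangian fibration \cite{O2,EM}.

By Baire's theorem, $\bigcap_mO_m$ is a dense $G_\delta$ set. At its points
no power of $A$ smaller than $A^n$ is possible in Theorem \ref{t:main}.
$\blacksquare$

\begin{remark}
The first paragraph applies to any fibration whose general fibre is a torus.
So in case (CY) the exponent $d-1$ is attained when $M$ is fibred in tori
over a curve.
\end{remark}

\end{document}
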